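\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\db}{\bar\partial}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Runge domains for the focusing NLS equation]{Runge domains and
rational approximation for the focusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational solutions (rogue waves) of the focusing nonlinear
Schr\"odinger equation are shown to play the role that polynomials play in
Runge's theorem. A smooth solution on a connected open set of space-time is
a limit of rational solutions if and only if it extends to the set obtained
by filling in the gaps of each time slice. A bounded regular open set,
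connected or not, has the Runge property if and only if its slices are
intervals. No smallness is assumed, and the rational solutions can be
replaced by the iterated Darboux transforms of any one global solution at
any one non-real spectral parameter. For the defocusing equation,
approximation by bounded solutions already fails on a strip.
\end{abstract}

\maketitle

\section{Introduction}

Runge proved in 1885 that a holomorphic function on a simply connected plane
domain is a locally uniform limit of polynomials. Seventy years later Lax
\cite{La} and Malgrange \cite{Mal} extended the approximation of local by
global solutions to linear elliptic equations. For evolution equations the
relevant geometry is that of the time slices. Given a set $\Omega$ of points
$z=(x,t)\in\R^2$, write
\begin{equation}\label{hull}
\Omega_t=\{x:(x,t)\in\Omega\},\qquad
\widehat\Omega=\{(x,t):x\in\operatorname{conv}\Omega_t\}.
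\end{equation}
The set $\widehat\Omega$ is open if $\Omega$ is open, and compact if
$\Omega$ is compact. Runge theorems under a condition on the slices, which
in one space dimension reads $\widehat\Omega=\Omega$, are known for the heat
equation \cite{Jo} and for the free Schr\"odinger equation \cite{Ka,EP}.
Their proofs depend on linearity, and the application to the
Gross--Pitaevskii equation in \cite{EP} is made after a rescaling which
renders the nonlinear term negligible. A nonlinear Runge theorem in the
elliptic setting, for the $p$-Laplacian, has appeared recently \cite{pL}.

Our concern is with the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\mathcal N(q):=iq_t+q_{xx}+2|q|^2q=0 .
\end{equation}
By a solution we mean a $C^\infty$ solution, and we call it global if it is
defined on $\R^2$. Limits on an open set are uniform on compact subsets,
together with all derivatives. Zakharov and Shabat \cite{ZS72} found that
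\eqref{nls} is the compatibility condition of
\begin{equation}\label{lax}
\Psi_x=X\Psi,\qquad \Psi_t=T\Psi,
\end{equation}
where
$$
X=-ik\sigma+Q,\quad T=2kX+i\sigma(Q_x-Q^2),\quad
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
$$
For $q$ defined on a convex neighbourhood of the origin, let $\Psi_q(z,k)$
be the matrix solution with $\Psi_q(0,k)=\I$. It is entire in $k$ and has
determinant one.

Explicit solutions are produced by the Darboux transformation \cite{MS,TU}.
Let $p$ be a global solution, let $\im\lambda>0$, and let $\psi$ be a
nonzero vector solution of \eqref{lax} for $p$ at $k=\lambda$. Then
$\tilde p=p+4(\im\lambda)\psi_1\bar\psi_2/|\psi|^2$ is a global solution,
and with $P=\psi\psi^*/|\psi|^2$ one has
\begin{equation}\label{darb}
\Psi_{\tilde p}(z,k)=b(z,k)\Psi_p(z,k)b(0,k)^{-1},\qquad
b=\I-P+\frac{k-\lambda}{k-\bar\lambda}\,P .
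\end{equation}
Denote by $\mathcal D(p,\lambda)$ the set of solutions reached from $p$ by
finitely many such steps, all at the same $\lambda$. The elements of
$\mathcal D(e^{2it},i)$ are rational functions of $(x,t)$ multiplied by
$e^{2it}$. We call them the rational solutions; they are Peregrine's rogue
wave and its analogues of higher order \cite{Pe,GLL,BM}. Starting instead
from $p=0$, and using distinct values of $\lambda$, gives the multisolitons.

A basic question about any such family is which solutions lie in its
closure. For the multisolitons of the Korteweg--de Vries equation it was
taken up by Marchenko \cite{Ma} (see also \cite{GKZ}). For \eqref{nls},
Grinevich \cite{Gr} showed that smooth periodic solutions are limits of
finite-gap ones. Limits of multisolitons have been constructed for various
classes of spectral data in the theory of soliton gases \cite{BGO,JT,GJZZ},
and a rescaled sequence of rational solutions is known to converge to a
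solution of Painlev\'e III type \cite{BLM}. All of these limits are global
solutions with special spectral data. To our knowledge, the literature
determines neither the closure of the rational solutions, nor the open sets
on which every solution of \eqref{nls} is a limit of global ones.

We answer these two questions. If $\widehat\Omega=\Omega$, every solution on
$\Omega$ is a limit of rational solutions, and indeed of elements of any
given $\mathcal D(p,\lambda)$ (Proposition \ref{P2}). On an arbitrary
connected open set, the limits are exactly the solutions which extend to
$\widehat\Omega$ (Proposition \ref{P3}). And among bounded open sets which
are regular, that is, equal to the interior of their closure, the condition
$\widehat\Omega=\Omega$ is also necessary for every solution to be a limit
of global ones (Proposition \ref{P4}). The passage from a non-convex set to
a large disc is made with Hankel operators in Sections 2 and 3. The disc is
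treated in Section 4, and the converse statements in Section 5.

\section{Hankel operators}

Let $\mathcal S_-$ be the space of smooth functions on $\R$ which decay
rapidly at $-\infty$ with all their derivatives. For $\phi\in\mathcal S_-$
and $x\in\R$, let $V$ be the integral operator on $L^2(0,\infty)$ with
kernel $\phi(x-y-y')$. Its adjoint $V^*$ has kernel $\bar\phi(x-y-y')$.
Write $\delta$ for the delta function at $0$, so that
$(V\delta)(y)=\phi(x-y)$, and specify $K(x,y)$, $L(x,y)$ by
\begin{equation}\label{KL}
K+VL=V\delta,\qquad L-V^*K=0 .
\end{equation}
The operator acting on $(K,L)$ is the identity plus a skew-adjoint operator.
It therefore has an inverse of norm at most one, however large $\phi$ may
be. Set
\begin{equation}\label{H}
H[\phi](x)=K(x,0)=\langle\delta|(\I+VV^*)^{-1}V\delta\rangle .
\end{equation}
Since $V$ and $V^*$ map $L^2$ to Schwartz functions on $[0,\infty)$, both
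$K$ and $L$ are Schwartz in $y$ and smooth in $x$. Moreover $H[\phi]$, as an
element of $C^\infty[a,b]$, depends only on the restriction of $\phi$ to
$(-\infty,b]$, and does so continuously in the Schwartz topology.

With $D=\partial_y$ and $(V\delta\otimes\delta)f=f(0)V\delta$, integration
by parts gives
\begin{equation}\label{comm}
V_x=-DV=VD+V\delta\otimes\delta ,
\end{equation}
and the same holds for $V^*$. This rank one anticommutator is the device by
which Fredholm determinants are identified with gap probabilities and
$\tau$-functions in \cite{FS} and \cite{DF}. Here it gives short proofs of
two facts from inverse scattering, which go back to \cite{ZS72,ZS74} (see
\cite{Po,DMSW} for the operator formulation).

\begin{lemma}\label{L1}
With $q=H[\phi]$ one has
\begin{equation}\label{gour}
K_x+K_y=-q\bar L,\qquad L_x=q\bar K .
\end{equation}
If $\phi$ is a smooth function of $t$ with values in $\mathcal S_-$, and
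$i\phi_t+\phi_{xx}=0$, then $q$ satisfies \eqref{nls}.
\end{lemma}
\begin{proof}
Say that a pair $(A,B)$ has source $h$ if $A+VB=0$ and $B-V^*A=h$. The
source determines the pair. Conjugating \eqref{KL} shows that
$(-\bar L,\bar K)$ has source $V^*\delta$. With $E=\partial_x+D$, it follows
from \eqref{comm} that
\begin{equation}\label{rules}
E(Vf)=Vf_x,\qquad (V^*f)_x=V^*Ef+f(x,0)V^*\delta .
\end{equation}
Applying $E$ and $\partial_x$ to the two equations \eqref{KL}, we see that
$(EK,L_x)$ has source $qV^*\delta$. This proves \eqref{gour}. In the same
way $(-E\bar L,\bar K_x)$ has source $V_x^*\delta-\ell V^*\delta$, where
$\ell=\bar L(x,0)$. From \eqref{gour} at $y=0$ we have $\ell_x=|q|^2$ and
\begin{equation}\label{Kyy}
K_y(x,0)=-q_x-q\ell,\qquad
K_{yy}(x,0)=q_{xx}+q_x\ell+|q|^2q-q\bar L_y(x,0).
\end{equation}

Next apply $\partial_t-iD^2$ and $\partial_t$ to \eqref{KL}, using
$V_t=iD^2V$ and
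$$
V_t^*K=-iV^*_{xx}K=-i\big(V^*K_{yy}+K_y(x,0)V^*\delta+qV_x^*\delta\big).
$$
The pair $(K_t-iK_{yy},L_t)$ is found to have source
$iq_xV^*\delta-iq(V_x^*\delta-\ell V^*\delta)$. Hence
$K_t-iK_{yy}=-iq_x\bar L+iqE\bar L$. At $y=0$, by \eqref{Kyy}, this reads
$q_t=iq_{xx}+2i|q|^2q$.
\end{proof}

\begin{lemma}\label{L2}
Let $f$ be smooth and vanish for $x\le x_0$. There is a smooth $\phi$,
vanishing for $x\le x_0$, such that $H[\phi]=f$. For each $b$, its
restriction to $(-\infty,b]$ depends only on that of $f$.
\end{lemma}
\begin{proof}
For $y\ge0$ solve by iteration the system
\begin{align*}
K(x,y)&=f(x-y)-\int_0^y f(x-s)\bar L(x-s,y-s)\,ds,\\
L(x,y)&=\int_{x_0}^x f(s)\bar K(s,y)\,ds,
\end{align*}
which is of Volterra type in $x$. The solution is smooth, vanishes for
$y\ge x-x_0$, and satisfies \eqref{gour} with $q=f=K(\cdot,0)$. Define
$\phi$ by the Volterra equation
$$
\phi(x)=f(x)+\int_0^\infty L(x,y)\phi(x-y)\,dy .
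$$
Put $R_1=K+VL-V\delta$ and $R_2=L-V^*K$. By \eqref{rules},
$ER_1=-f\bar R_2$ and $\partial_xR_2=f\bar R_1$. Also $R_1(x,0)=0$ by the
choice of $\phi$, while $R_2=0$ for $x\le x_0$. Thus $(R_1,R_2)$ solves the
homogeneous Volterra system and must vanish. So \eqref{KL} holds and
$H[\phi]=f$. The last assertion is clear from the construction.
\end{proof}

These lemmas allow a profile to be changed on a half-line in a very short
time, with almost no effect on the complementary half-line. For the linear
equation this is done with the Holmgren--Tychonoff series, as in the
flatness method of control theory \cite{MRR}.

\begin{lemma}\label{L3}
Let $f^\pm\in C_c^\infty(\R)$ agree on $(-\infty,0]$, and let $a>0$. There
are solutions $r_\epsilon$ of \eqref{nls} on $[-a,a]\times[0,\epsilon]$ with
$r_\epsilon(\cdot,0)=f^-$ such that, as $\epsilon\to0^+$,
$$
r_\epsilon(\cdot,\epsilon)\to f^+\ \text{ in }C^\infty[-a,a],\qquad
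r_\epsilon(\cdot,t)\to f^-\ \text{ in }C^\infty[-a,0],
$$
the second limit being uniform in $t\in[0,\epsilon]$.
\end{lemma}
\begin{proof}
By Lemma \ref{L2} and a cutoff to the right of $a$, there are
$\phi^\pm\in C_c^\infty(\R)$ which agree on $(-\infty,0]$ and satisfy
$H[\phi^\pm]=f^\pm$ for $x\le a$. Let
$d(\cdot,t)=e^{it\partial_x^2}(\phi^+-\phi^-)$ for $t\ge0$, and $d=0$ for
$t<0$. Choose $\rho\ge0$ with integral one and support in $[0,\epsilon]$,
such that $|\rho^{(m)}|\le C_\epsilon^{m+1}m!^{3/2}$ for all $m$. Then
$$
u(x,t)=\int\rho(s)d(x,t-s)\,ds
$$
is smooth, and $iu_t+u_{xx}=i\rho(t)(\phi^+-\phi^-)(x)$. So $u$ solves the
free equation for $x\le0$, and also for $t\ge\epsilon$. Placing the time
derivatives on $\rho$ gives, with a new $C_\epsilon$,
\begin{equation}\label{gev}
|\partial_t^mu|+|\partial_t^mu_x|\le C_\epsilon^{m+1}m!^{3/2}.
\end{equation}
Let $\tilde u=u$ for $x\le0$, and for $x\ge0$ let
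$$
\tilde u(x,t)=\sum_{m=0}^\infty(-i\partial_t)^m
\Big(u(0,t)\frac{x^{2m}}{(2m)!}+u_x(0,t)\frac{x^{2m+1}}{(2m+1)!}\Big).
$$
By \eqref{gev} the series converges with all derivatives. It is the Taylor
series of $u$ at $x=0$, so $\tilde u$ is a smooth solution of the free
equation on $\R^2$, vanishing for $t\le0$. For $t\ge\epsilon$, the relation
$u_{xx}=-iu_t$ and \eqref{gev} show that $u$ is entire in $x$, so that
$\tilde u=u$ there.

Take $r_\epsilon=H[e^{it\partial_x^2}\phi^-+\tilde u(\cdot,t)]$, which is a
solution by Lemma \ref{L1}. As $\epsilon\to0$, the argument of $H$ at
$t=\epsilon$ tends to $\phi^+$ in the Schwartz space. On $(-\infty,0]$ it
tends to $\phi^-$ in the Schwartz topology, uniformly in
$t\in[0,\epsilon]$. The continuity of $H$ gives the two limits.
\end{proof}

\section{Enlargement of the domain}

Let $H^\infty=\bigcap_sH^s(\R)$. We use the standard theory of the Cauchy
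problem (see e.g.\ \cite{Ca}) in the following form. For $f\in H^\infty$ and
$F\in C([a,b];H^\infty)$, the problem
\begin{equation}\label{cp}
\mathcal N(u)=F,\qquad u(a)=f
\end{equation}
has a unique solution in $C([a,b];H^\infty)$. It depends continuously on
$(f,F)$, and is smooth if $F$ is. For $F=0$ and $s\ge1$, the flow over a
short time $h$ has Lipschitz constant $e^{Ch}$ on any bounded set of $H^s$.
(The local theory uses only that $H^s$ is an algebra. The mass and energy
identities, with the Gagliardo--Nirenberg inequality, bound the $H^1$ norm.)

Fix $N>1$. By a \emph{trajectory} we mean a continuous, piecewise smooth
path $u:[a,b]\to H^\infty$ which satisfies \eqref{nls} for $|x|\le N$. In
that strip a trajectory is smooth across the junctions, because \eqref{nls}
expresses all time derivatives through space derivatives. For the same
reason, convergence of solutions need only be checked for space derivatives.

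\begin{lemma}\label{L4}
{\rm(i)} If $u$ is a trajectory starting at $f$, and $f_n\to f$ in
$H^\infty$, then there are trajectories $u_n$ starting at $f_n$ which
converge uniformly to $u$.

{\rm(ii)} If $f^\pm\in H^\infty$ agree on a closed half-line $J$, then there
are trajectories $u_\epsilon$ on $[0,\epsilon]$, starting at $f^-$, such
that $u_\epsilon(\epsilon)\to f^+$ in $H^\infty$, while
$u_\epsilon(t)\to f^-$ in $C^\infty(J\cap[-N,N])$ uniformly in $t$.
\end{lemma}
\begin{proof}
For (i), solve \eqref{cp} with $F=\mathcal N(u)$ on each smooth piece. For
(ii), let $\chi\in C_c^\infty(\R)$ equal one near $[-N,N]$. After cutting
off $f^\pm$ far away, and a translation or reflection, Lemma \ref{L3}
provides $r_\epsilon$ on an interval containing the support of $\chi$. Set
$u_\epsilon=\chi r_\epsilon+(1-\chi)\big(f^-+(t/\epsilon)(f^+-f^-)\big)$.
\end{proof}

The trajectories in (ii) may be very large outside $J$, so their stability
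under (i) is not uniform in $\epsilon$. As in geometric control theory, we
get around this by working with the closure of the attainable set.

\begin{prop}\label{P1}
Let $q$ be a solution on an open set $\Omega$ with $\widehat\Omega=\Omega$,
and let $\mathcal K\subset\Omega$ be compact. For any $r\in\mathbb N$ and
$\eta>0$, and any closed disc $\mathcal B\supset\mathcal K$ centred at the
origin, there is a solution $u$ on a neighbourhood of $\mathcal B$ such that
$|\partial_x^m(u-q)|<\eta$ on $\mathcal K$ for $m\le r$.
\end{prop}
\begin{proof}
Let $\mathcal B$ have radius $N-1$. Since $\widehat{\mathcal K}$ is a
compact subset of $\Omega$, there is $v\in C_c^\infty(\R^2)$ equal to $q$
near $\widehat{\mathcal K}$. Then $F=\mathcal N(v)$ vanishes near
$\widehat{\mathcal K}$.

First we replace $F$ by impulses. Divide $[-N,N]$ into steps of length $h$
by points $t_j=-N+jh$. Let $v_h$ follow the unforced flow between these
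times, with
$$
v_h(t_0-)=v(t_0),\qquad v_h(t_j+)=v_h(t_j-)-ihF(t_j).
$$
By Taylor's formula, one step of this scheme applied to $v(t_j)$ gives
$v(t_{j+1})+O(h^2)$ in $H^{r+1}$. The Lipschitz bound for the flow then
gives $v_h-v=O(h)$ in $H^{r+1}$, uniformly in $t$. Fix $h$ so that
$|\partial_x^m(v_h-v)|<\eta/2$ everywhere, for $m\le r$.

Call a trajectory $u$ on $[a,b]$ \emph{accurate} if
$|\partial_x^m(u-v)|<\eta$ for $m\le r$ at all points of $\mathcal K$ with
$a\le t\le b$. Let $\mathcal A$ be the closure in $\R\times H^\infty$ of the
set of end points $(b,u(b))$ of accurate trajectories which start at time
$-N$. We claim that
\begin{equation}\label{step}
(a,u(a))\in\mathcal A\ \text{ and }\ u\text{ accurate on }[a,b]
\quad\Longrightarrow\quad (b,u(b))\in\mathcal A .
\end{equation}
Indeed, take accurate trajectories from time $-N$ with end points
$(a_n,f_n)\to(a,u(a))$. Continue them by the $u_n$ of Lemma \ref{L4}(i),
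shifted in time by $a_n-a$. If infinitely many of the continuations violated
the inequality at points of $\mathcal K$, then $u$ would violate it at a
limit of these points. So they are accurate for large $n$, and their end
points tend to $(b,u(b))$.

We show by induction that $(t_j,v_h(t_j\pm))\in\mathcal A$. The trajectory
of length zero gives $(t_0,v_h(t_0-))\in\mathcal A$, and \eqref{step} takes
us from $t_j+$ to $t_{j+1}-$. It remains to cross an impulse. As $F(t_j)$
has compact support and vanishes near the convex hull of
$\mathcal K_{t_j}$, it is a sum of two functions in $C_c^\infty(\R)$, each
vanishing on a half-line with $\mathcal K_{t_j}$ in its interior. The
impulse therefore consists of two successive jumps $f^-\mapsto f^+$ of the
kind in Lemma \ref{L4}(ii), and in both of them $f^-=v_h(t_j-)$ near
$\mathcal K_{t_j}$. By the compactness argument just used, the trajectories
$u_\epsilon$, started at time $t_j$, are accurate for small $\epsilon$. Thus
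$(t_j,f^-)\in\mathcal A$ implies
$(t_j+\epsilon,u_\epsilon(\epsilon))\in\mathcal A$. Since $\mathcal A$ is
closed, it implies $(t_j,f^+)\in\mathcal A$, which completes the induction.

In particular $\mathcal A$ contains a point with time coordinate $N$. Hence
there is an accurate trajectory on $[-N,b]$ with $b>N-1$, and this is the
required solution.
\end{proof}

\section{Darboux transformations}

Fix a global solution $p$ and a closed disc $\mathcal B$ of radius $R$ about
the origin. For a $2\times2$ matrix function of $k$, put
$$
A^\dagger(k)=\sigma_2\overline{A(\bar k)}\sigma_2,\qquad
\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.
$$
This operation is antilinear, preserves products, and commutes with
$\db=\partial/\partial\bar k$. It fixes $X$, $T$ and $\Psi_q$. For a
continuous $w(k)$ with $w^\dagger=w$, set
$$
W=\Psi_pw\Psi_p^{-1},\qquad
\|w\|_n=\sup_{z\in\mathcal B,\,k\in\mathbb C}(1+|k|)^n|W(z,k)| .
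$$
Four lemmas are needed. The first is the $\db$-dressing method \cite{ZM},
combined with a vanishing argument in the manner of Zhou \cite{Zh}.

\begin{lemma}\label{L5}
Let $\|w\|_{2r+5}<\infty$. For each $z\in\mathcal B$ there is a unique
continuous $g$ such that
$$
\db g=gW,\qquad g\to\I\quad(k\to\infty).
$$
The limit $g_1=\lim k(g-\I)$ exists, and $p[w]:=p+2i(g_1)_{12}$ is an
element of $C^r(\mathcal B)$ depending continuously on $w$ in this norm. If
$w$ has compact support, then $p[w]$ is a global solution, and for large
$|k|$
\begin{equation}\label{dress}
\Psi_{p[w]}(z,k)=g(z,k)\Psi_p(z,k)g(0,k)^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
The problem is $g=\I+\db^{-1}(gW)$, where $\db^{-1}$ is convolution with
$1/\pi k$. The operator $g\mapsto\db^{-1}(gW)$ is compact on the continuous
functions on the Riemann sphere, with norm at most
$C\sup_k(1+|k|)^3|W|$. So for existence and uniqueness it suffices to show
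that a solution tending to zero vanishes.

If $g$ is such a solution then so is $g^\dagger$, and we may suppose
$g^\dagger=g$. The function $\exp(-\db^{-1}\operatorname{tr}W)\det g$ is
entire and tends to zero, so $\det g=0$. For real $k$ we have
$\det g=|g_{11}|^2+|g_{12}|^2$, and thus $g=0$ on $\R$. On any small disc
the equation has an invertible solution $g_0$, by contraction, and
$gg_0^{-1}$ is holomorphic. The zeros therefore propagate, and $g=0$.

We have $g_1=\pi^{-1}\int gW\,d^2k$. Since $W_x=[X,W]$ and $W_t=[T,W]$, with
$X,T$ those of $p$, each derivative in $z$ costs at most two powers of $k$.
This gives the regularity and continuity of $p[w]$.

If $w$ has compact support, the above applies to every disc, and $g$ is
holomorphic near $k=\infty$. Let $X'$ and $T'$ be the polynomial parts of
$gXg^{-1}$ and $gTg^{-1}$. Then $g_x+gX-X'g$ and $g_t+gT-T'g$ solve the
$\db$-equation and tend to zero, so they vanish. We find
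$X'=-ik\sigma+Q'$ with $Q'=Q+i[\sigma,g_1]$, which is the matrix belonging
to $p[w]$ because $g^\dagger=g$. This formula, together with the diagonal
part of the $k^{-1}$ term of $g_x+gX=X'g$, gives
$$
-2\partial_xg_1=i\sigma(Q'_x-Q'^2)-i\sigma(Q_x-Q^2).
$$
Hence $T'=2kX'-2\partial_xg_1+i\sigma(Q_x-Q^2)=2kX'+i\sigma(Q'_x-Q'^2)$.
So $g\Psi_p$, which is invertible for large $|k|$, solves \eqref{lax} for
$p[w]$. Both \eqref{nls} and \eqref{dress} follow.
\end{proof}

The second lemma is the usual large $k$ expansion (cf.\ \cite{FT}). Put
$\theta=kx+2k^2t$ and $\omega=\im\theta$.

\begin{lemma}\label{L6}
Let $q$ be a solution near a compact convex set, let $\Psi$ be a fundamental
solution of \eqref{lax} there, and let $n\ge2$. There is a polynomial
$M=\I+M_1/k+\cdots$ in $1/k$, with smooth coefficients, such that
$M^\dagger=M$, $2i(M_1)_{12}=q$ and
\begin{equation}\label{M}
M_x-XM-ikM\sigma=O(k^{-n}),\qquad M_t-TM-2ik^2M\sigma=O(k^{-n}).
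\end{equation}
Uniformly for $z,z'$ in the set, as $k\to\infty$,
\begin{equation}\label{prop}
\Psi(z)\Psi(z')^{-1}=M(z)\Big(e^{-i(\theta(z)-\theta(z'))\sigma}
+O\big(|k|^{-n}e^{|\omega(z)-\omega(z')|}\big)\Big)M(z')^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
The equation $XZ-Z_x=Z(-ik\sigma+\alpha)$ recursively determines formal
series $Z=\I+\sum_{j\ge1}Z_jk^{-j}$ and $\alpha=\sum_{j\ge1}\alpha_jk^{-j}$,
with $Z_j$ off-diagonal and $\alpha_j$ diagonal. They are fixed by
$\dagger$, and $Z_1=-\frac i2\sigma Q$, $\alpha_1=\frac i2\sigma Q^2$. Write
$Z^{-1}(TZ-Z_t)=-2ik^2\sigma+\beta$. By compatibility, the off-diagonal part
$\beta^o$ satisfies $\beta^o_x=[-ik\sigma+\alpha,\beta^o]$. Its leading
coefficient would commute with $\sigma$, so $\beta^o=0$. It follows that
$\alpha_t=\beta_x$, and that $\beta=2\alpha_1-i\sigma Q^2+O(1/k)=O(1/k)$.
Truncating the series $Z\exp\int(\alpha\,dx+\beta\,dt)$ gives \eqref{M}.

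Now $\Phi=M^{-1}\Psi$ satisfies $d\Phi=(-i\sigma\,d\theta+O(k^{-n}))\Phi$.
As $\omega$ is monotone on the segment from $z'$ to $z$, Gronwall's
inequality along this segment gives \eqref{prop}.
\end{proof}

The third lemma shows that every solution on the disc is a dressing of $p$.
Its proof adapts the idea of Fokas and Its \cite{FI} of normalizing each
column of $\Psi$ at a suitable extreme point of the domain.

\begin{lemma}\label{L7}
Let $q$ be a solution near $\mathcal B$, and let $n\ge6$. Then $q=p[w]$ on
$\mathcal B$ for some $w$ with $\|w\|_{n-1}<\infty$.
\end{lemma}
\begin{proof}
We have $\omega=z\cdot\nu$ with $\nu=(\im k,2\im k^2)$. The points
$z_\pm(k)=\pm R\nu/\sqrt{1+|\nu|^2}$ of $\mathcal B$ are smooth in $k$, with
$\db z_\pm=O(k)$ and $z_\pm(\bar k)=z_\mp(k)$. They satisfy
\begin{equation}\label{ext}
\omega(z_-)-R\le\omega(z)\le\omega(z_+)+R\qquad(z\in\mathcal B).
\end{equation}
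Let $Y=\Psi_q^{-1}Me^{-i\theta\sigma}$, with $M=M^q$ from Lemma \ref{L6}.
Form $G_q(k)$ from the first column of $Y(z_-(k),k)$ and the second column
of $Y(z_+(k),k)$. Since $\dagger$ fixes $Y$ and builds each column from the
other, $G_q^\dagger=G_q$. We assert that $m_q=\Psi_qG_qe^{i\theta\sigma}$
satisfies, uniformly on $\mathcal B$,
\begin{equation}\label{m}
m_q=M^q+O(k^{-n}),\qquad \db m_q=O(k^{1-n}).
\end{equation}
Indeed, its first column is that of
$e^{i(\theta(z)-\theta(z_-))}\Psi_q(z)\Psi_q(z_-)^{-1}M(z_-)$. By
\eqref{ext}, the scalar factor cancels the exponential in the error term of
\eqref{prop} up to a factor $e^{2R}$. The second column is similar, and the
first estimate follows. For the second, note that $Y$ is holomorphic in $k$,
so $\db$ acts only through $z_\pm$. By \eqref{M},
$d_zY=\Psi_q^{-1}O(k^{-n})e^{-i\theta\sigma}$. So the same computation
applies with $M(z_\pm)$ replaced by a matrix of size $O(k^{1-n})$.

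Define $G_p$ and $m_p$ likewise. By \eqref{m} at $z=0$,
$G_qG_p^{-1}\to\I$. Let $\chi$ be a smooth radial cutoff, zero on a large
disc and one near infinity. Then $\Gamma=\I+\chi(G_qG_p^{-1}-\I)$ is smooth
and invertible on $\mathbb C$. Set $w=\Gamma^{-1}\db\Gamma$ and
$g=\Psi_q\Gamma\Psi_p^{-1}$, so that $\db g=gW$. For large $k$ we have
$g=m_qm_p^{-1}$. Thus \eqref{m} gives $g\to\I$, $W=O(k^{1-n})$ and
$g_1=M_1^q-M_1^p$, whence $p[w]=q$.
\end{proof}

The last lemma is an analytic form of the density of polynomial loops, and
the proof follows that of Pressley and Segal \cite[\S3.5]{PS}. For
$\im\lambda>0$ and large $k$, let
$$
\mu(k)=\frac1{2i}\log\frac{k-\lambda}{k-\bar\lambda}
=-\frac{\im\lambda}k+O(k^{-2}).
$$

\begin{lemma}\label{L8}
Let $\gamma$ be holomorphic near $k=\infty$, with $\gamma(\infty)=\I$,
$\gamma^\dagger=\gamma$ and $\det\gamma=1$. On some neighbourhood of
infinity, $\gamma$ is a uniform limit of finite products of matrices
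$e^{\mu U}$ with $U\in\mathfrak{su}(2)$ and $U^2=-\I$.
\end{lemma}
\begin{proof}
The function $\xi=\sin2\mu$ is a local coordinate at infinity, and is real
for real $k$. Hence $\log\gamma=\sum_{j\ge1}\xi^jA_j$ with
$A_j\in\mathfrak{su}(2)$, uniformly on some set $|k|>\rho>|\lambda|$. The
products form a group. Let $\mathcal G$ be its closure among the invertible
bounded holomorphic matrix functions on $|k|>\rho$, and let $\mathfrak g$
consist of the $A$ with $e^{sA}\in\mathcal G$ for all real $s$. By the
Lie--Trotter formulas, $\mathfrak g$ is a closed real Lie algebra containing
the tangent at $\I$ of every differentiable curve in $\mathcal G$.

Let $U,U'\in\mathfrak{su}(2)$ anticommute and have square $-\I$. The curves
$$
s\mapsto e^{\mu(\pm U\cos s+U'\sin s)}e^{\mp\mu U}
$$
have tangents $U'\sin\mu\,(\cos\mu\mp U\sin\mu)$ at $s=0$, and their sum is
$\xi U'$. So $\xi\,\mathfrak{su}(2)\subset\mathfrak g$. Taking commutators
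gives $\xi^j\mathfrak{su}(2)\subset\mathfrak g$ for all $j\ge1$. Thus
$\log\gamma\in\mathfrak g$ and $\gamma\in\mathcal G$.
\end{proof}

\begin{prop}\label{P2}
Let $\Omega\subset\R^2$ be open with $\widehat\Omega=\Omega$. Let $p$ be any
global solution, and let $\im\lambda>0$. Then every solution on $\Omega$ is
a limit of elements of $\mathcal D(p,\lambda)$.
\end{prop}
\begin{proof}
By Proposition \ref{P1}, it suffices to approximate in $C^r(\mathcal B)$ a
solution $q$ defined near $\mathcal B$. Apply Lemma \ref{L7} with $n=2r+7$.
Radial cutoffs of $w$ converge to $w$ in the norm $\|\cdot\|_{2r+5}$. By
Lemma \ref{L5} we may therefore assume that $q=p[w]$ with $w$ of compact
support.

Let $\gamma$ be holomorphic near infinity with $\gamma(\infty)=\I$ and
$\gamma^\dagger=\gamma$. Say that a global solution $q'$ \emph{belongs to}
$\gamma$ if $\Psi_{q'}\gamma\Psi_p^{-1}\to\I$ as $k\to\infty$, for each $z$.
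Multiplying $\gamma$ by a scalar function tending to one does not affect
this property. At most one solution belongs to $\gamma$: if $q'$ and $q''$
both do, then $\Psi_{q'}\Psi_{q''}^{-1}$ is entire and tends to $\I$. There
is also at least one. Put $\Gamma=\I+\chi(\gamma-\I)$, with $\chi$ as in the
proof of Lemma \ref{L7}, and $w_\gamma=\Gamma^{-1}\db\Gamma$. Then
$w_\gamma$ has compact support, the corresponding $g(0,\cdot)$ is $\Gamma$,
and $p[w_\gamma]$ belongs to $\gamma$ by \eqref{dress}.

By \eqref{dress} again, $q$ belongs to
$\gamma=g(0,\cdot)/\sqrt{\det g(0,\cdot)}$, where now $g$ corresponds to
$w$. Thus $q=p[w_\gamma]$. Let $\gamma_j\to\gamma$ be products as in Lemma
\ref{L8}, and fix $\chi$ with support in the region of uniform convergence.
Then $w_{\gamma_j}\to w_\gamma$ uniformly, with supports in a fixed compact
set. Hence $p[w_{\gamma_j}]\to q$ in $C^r(\mathcal B)$.

Finally, each $U$ has the form $i(2P_0-\I)$ with $P_0$ an orthogonal
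projection of rank one. Then $e^{\mu U}=e^{-i\mu}b(0,k)$, where $b$ is the
matrix \eqref{darb} with $\psi(0)$ spanning the range of $P_0$. Iterating
\eqref{darb} produces an element of $\mathcal D(p,\lambda)$ which belongs to
$\gamma_j$. By uniqueness it is $p[w_{\gamma_j}]$.
\end{proof}

\begin{cor}\label{C1}
If $\Omega$ is open and $\widehat\Omega=\Omega$, every solution on $\Omega$
is a limit of global solutions of the form $e^{2it}f(x,t)$ with $f$
rational.
\end{cor}
\begin{proof}
We check that the elements of $\mathcal D(e^{2it},i)$ have this form. For
$p=e^{2it}$,
$$
e^{-it\sigma}\Psi_p=\exp\big((x+2kt)X_0\big),\qquad
X_0=\begin{pmatrix}-ik&1\\-1&ik\end{pmatrix},\qquad X_0^2=-(k^2+1)\I .
$$
The Taylor coefficients of this matrix at $k=i$ are polynomials in $(x,t)$.
Whenever these coefficients are rational, a Darboux step at $\lambda=i$ has
$e^{-it\sigma}Pe^{it\sigma}$ rational. It therefore adds $e^{2it}$ times a
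rational function to the solution, and by \eqref{darb} the new Taylor
coefficients are rational too.
\end{proof}

The values of $\lambda$ in the factors of $\gamma_j$ can be moved slightly
so as to become distinct. With $p=0$ this shows that multisolitons may be
used as well. Note also that $\Omega$ need not be connected. Taking it to be
a union of disjoint horizontal strips, we see that a single rational
solution can approximate, on a given bounded interval, arbitrary smooth
profiles prescribed at finitely many distinct times.

\section{Obstructions to approximation}

A sequence of polynomials which converges on an annulus also converges in
the hole. There is a similar principle for \eqref{nls}, with
$\widehat\Omega$ in place of the polynomial hull, and it shows that
Proposition \ref{P2} accounts for all limits on connected sets.

\begin{prop}\label{P3}
Let $q$ be a solution on a connected open set $\Omega$. Let $p$ be any
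global solution, and let $\im\lambda>0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $q$ is a limit on $\Omega$ of elements of $\mathcal D(p,\lambda)$.
\item[(b)] $q$ is a limit on $\Omega$ of global solutions.
\item[(c)] $q$ extends to a solution on $\widehat\Omega$.
\end{enumerate}
\end{prop}
\begin{proof}
Clearly (a) implies (b), and (c) implies (a) by Proposition \ref{P2} applied
to $\widehat\Omega$. Suppose that global solutions $q_n$ converge on
$\Omega$. We must show that they converge near each point $z_0=(x_0,t_0)$ of
$\widehat\Omega\setminus\Omega$.

The line $t=t_0$ contains points of $\Omega$ on both sides of $z_0$. Join
two of them by a simple polygonal path in $\Omega$. Along it $\arg(z-z_0)$
changes by an odd multiple of $\pi$. So some subpath has its ends on this
line, on opposite sides of $z_0$, and otherwise avoids the line. By the
symmetry $q(x,t)\mapsto\bar q(x,-t)$ we may suppose that it lies below.
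Prolong its two ends vertically within $\Omega$ to a time $t_1>t_0$, and
join them by a horizontal segment. This bounds a closed polygon $\Pi$ with
$z_0$ in its interior.

In the half-plane $t\le t_1$, the set $\Pi\cup\Omega$ is a relative
neighbourhood of $\Pi$. Choose a smooth $\chi$ on the half-plane, equal to
one near $\Pi$ and with compact support in this neighbourhood. Then
$$
\mathcal N(\chi q_n)=(i\chi_t+\chi_{xx})q_n+2\chi_x\partial_xq_n
+2(\chi^3-\chi)|q_n|^2q_n
$$
is supported in a fixed compact subset of $\Omega$, and so converges with
all derivatives. As $\chi q_n$ vanishes at early times, continuous
dependence in \eqref{cp} shows that $\chi q_n$ converges in $H^\infty$,
uniformly for $t\le t_1$. Thus $q_n$ converges near $z_0$.
\end{proof}

When $\Omega$ is not connected, the $q_n$ need not be bounded between the
components, and this argument is unavailable. The two sides of a gap are
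nevertheless coupled, because the transfer matrix across it obeys a bound
independent of the solution.

\begin{lemma}\label{L9}
Let $q$ be a limit of global solutions on an open set containing
$\{x_1,x_2\}\times[-\epsilon,\epsilon]$. Suppose that $q=q_x=0$ on
$\{x_1\}\times[-\epsilon,\epsilon]$ and on $\{x_2\}\times[-\epsilon,0]$.
Then $q=0$ on $\{x_2\}\times[0,\epsilon]$.
\end{lemma}
\begin{proof}
For the approximating solutions $q_n$, put
$A_n(t,k)=\Psi_{q_n}(x_2,t,k)\Psi_{q_n}(x_1,t,k)^{-1}$. Since $Q$ is
skew-Hermitian, $|A_n|\le e^{|x_2-x_1||\im k|}$. Pass to a subsequence along
which $A_n(0,\cdot)$ converges locally uniformly. The propagators of
$\Psi_t=T\Psi$ along the two segments converge as well. So
$A_n(t,\cdot)\to A(t,\cdot)$, where $A$ is entire of exponential type, has
determinant one, and satisfies
$$
A(t,k)=S(t,k)A(0,k)e^{2ik^2t\sigma}.
$$
Here $S$ is the propagator for $q$ from $(x_2,0)$ to $(x_2,t)$.

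For $t<0$ we have $S=e^{-2ik^2t\sigma}$. The off-diagonal entries of
$A(0,k)$ thus remain of exponential type when multiplied by
$e^{\mp4ik^2t}$, which forces them to vanish. Consequently, for $t>0$, the
matrix $Se^{2ik^2t\sigma}=A(t,k)A(0,k)^{-1}$ is of exponential type. By
\eqref{prop} it tends to $\I$ along the real and imaginary axes. The
Phragm\'en--Lindel\"of principle in each quadrant, followed by Liouville's
theorem, shows that it equals $\I$. Hence $T=-2ik^2\sigma$ on
$\{x_2\}\times[0,\epsilon]$, and so $q=0$ there.
\end{proof}

\begin{prop}\label{P4}
Let $\Omega$ be a bounded open set equal to the interior of its closure.
Every solution on $\Omega$ is a limit of global solutions if and only if
$\widehat\Omega=\Omega$.
\end{prop}
\begin{proof}
Sufficiency is contained in Proposition \ref{P2}. If
$\widehat\Omega\ne\Omega$, the open set $\widehat\Omega$ is not contained in
the closure of $\Omega$. After a translation in time, there are then
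$x_1<x_0<x_2$ and $\eta>0$ such that $\Omega$ contains
$\{x_1,x_2\}\times[-\eta,\eta]$ and is disjoint from
$[x_0-\eta,x_0+\eta]\times[-\eta,\eta]$.

Choose $N$ with $|x|<N$ on $\Omega$. Apply Lemma \ref{L4}(ii) to $f^-=0$ and
an $f^+\in C_c^\infty(\R)$ with $f^+(x_2)\ne0$. It gives $\epsilon<\eta$ and
a trajectory $u$ on $[0,\epsilon]$ with $u(0)=0$ and $u(x_2,\epsilon)\ne0$.
Let $\chi(x)$ be smooth, zero for $x\le x_0-\eta$ and one for
$x\ge x_0+\eta$. Define $q=0$ for $t\le0$ and $q=\chi u$ for
$0\le t\le\epsilon$, and continue $q$ by the unforced flow for
$t\ge\epsilon$. This is a solution on $\Omega$. By Lemma \ref{L9} it is not
a limit of global solutions.
\end{proof}

For a disconnected set with $\widehat\Omega\ne\Omega$ we have not determined
which solutions are limits. Nor do our arguments bound the number of Darboux
steps needed for a given accuracy.

Lastly we show that the sign of the nonlinear term matters. The defocusing
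equation $iq_t+q_{xx}-2|q|^2q=0$ is the compatibility condition of
\eqref{lax} with $-\bar q$ replaced by $\bar q$ in $Q$. It has the
stationary solution
$$
q''=2q^3,\qquad q(0)=1,\qquad q'(0)=0,
$$
which exists on the strip $|x|<1$ because
$\int_1^\infty(q^4-1)^{-1/2}dq>1$. Suppose this were a limit of global
solutions $q_n$, with each $q_n$ and $\partial_xq_n$ bounded on
$\R\times[0,2]$.

Take $k=i/\sqrt2$. The $x$-equation in \eqref{lax} is now a self-adjoint
Dirac system. By Weyl's theorem, for $q_n$ it has a solution $\psi$ which is
square integrable on $(-\infty,0)$ at $t=0$, and we normalize it by
$|\psi(0,0)|=1$. As $T$ is bounded, $\psi$ remains square integrable there
for $0\le t\le2$. Since $(\psi^*\sigma\psi)_x=\sqrt2|\psi|^2$, it follows
that $\psi^*\sigma\psi>0$. Along a subsequence we obtain a nonzero solution
$\psi$ for $q$ such that $\psi^*\sigma\psi$ is nonnegative and strictly
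increasing in $x$. It is therefore positive at $x=0$ for $0\le t\le2$. But at
$x=0$ one has
$T=i\sqrt2\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. At
time $\pi/(2\sqrt2)<2$ the moduli of the two components of $\psi$ have been
exchanged, so $\psi^*\sigma\psi$ has changed sign. This contradiction shows
that Proposition \ref{P2} has no defocusing analogue with bounded
approximants.

\end{document}
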